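# Sharp asymptotics for Brownian motion among Poissonian obstacles in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Brownian motion in $\mathbb R^d$, $d\ge2$, killed by a Poissonian potential with a smooth, radial, compactly supported profile. We determine the averaged survival probability and the Lifshitz tail of the integrated density of states up to a factor tending to one. The logarithm of either quantity is a polynomial of degree $d$ in the radius of the optimal clearing, plus a logarithmic term whose coefficient is explicit and independent of the potential. For $d=3$ the survival probability has the prefactor $t^{17/15+\pi^2/10}$. No smallness assumption is made. The proof combines the FKG inequality, Ward identities and an induction on scales.

## 1. Introduction

Let $d\ge2$, and let $W\colon\mathbb R^d\to[0,\infty)$ be smooth, radial, compactly supported and not identically zero. Under $\mathbb P$, let $\omega$ be a Poisson process of intensity one; other intensities reduce to this one by scaling. We call its points *obstacles* and put $V=\sum_{z\in\omega}W(\cdot-z)$. Let $\ell_t$ be the occupation measure up to time $t$ of a Brownian motion with generator $\Delta$. We study the *survival probability*

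$$S(t)=\mathbb E\,E_0\big[e^{-\langle\ell_t,V\rangle}\big]=E_0\Big[\exp\Big(-\int\big(1-e^{-W*\ell_t(z)}\big)\,dz\Big)\Big]\tag{1.1}$$

and the *integrated density of states* $N(\lambda)$ of $-\Delta+V$.

Let $B$ be the unit ball and $j$ the first positive zero of the Bessel function $J_{d/2-1}$. The classical results of [DV75, Pas77, Nak77] state that

$$\log N(j^2/r^2)\sim-|B|r^d,\qquad \log S(t)\sim-\frac{d+2}{2}|B|r_t^d,\qquad r_t=\Big(\frac{2j^2t}{d|B|}\Big)^{1/(d+2)}.\tag{1.2}$$

Both express that the dominant configurations contain a large ball free of obstacles.

Brydges, van der Hofstad and König [BHK07] proposed to evaluate functionals of local times beyond the exponential scale, including singular functionals on regions that grow with time. Their motivation was Luttinger's formal expansion [Lut83] of such expectations. The functional (1.1) is the basic example of this kind. Here we find every term of $\log S$ and $\log N$ that does not tend to zero. In particular, we obtain

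1. a surface term and $d-2$ further powers of the radius,
2. an explicit, universal power in front of the exponential,
3. convergence of the remaining factor, at a polynomial rate.

Section 2 contains the results. In Section 3 we study the obstacles near the boundary of the clearing, and in Section 4 we show that their free energy depends smoothly on the geometry. This is applied to a spherical shell in Section 5, and the theorems are proved in Section 6. Section 7 discusses earlier work and the origin of the methods.

## 2. Asymptotics beyond the exponential scale

For $k\ge1$ put $p=k+d/2-1$. The dimension of the space of spherical harmonics of degree $k$ is a polynomial $m(p)$. The power series of $J_p$ shows that

$$\mathsf s(p)=\frac1p\Big(\frac d2+\frac{jJ_p'(j)}{J_p(j)}\Big)=1+\frac d{2p}-\frac{j^2}{2p^2}+O(p^{-3})$$

is a smooth function of $1/p$ up to $1/p=0$. Let $\varrho_d$ be the coefficient of $1/p$ in the expansion of $m(p)\log\mathsf s(p)$. Let $\zeta_d$ be the value at $s=0$ of the meromorphic continuation of $\sum_{k\ge2}m(p)p^{-s}$. Define

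$$b_d=\tfrac12\big((d-1)^2+\zeta_d-\varrho_d\big).\tag{2.1}$$

**Theorem 2.1 (Lifshitz tail).** *There are $c=c(d)>0$ and real numbers $a_0,\dots,a_{d-1}$, depending on $d$ and $W$, such that, as $r\to\infty$,*

$$N(j^2/r^2)=r^{b_d}\exp\Big(-|B|r^d+\sum_{i=0}^{d-1}a_ir^i\Big)\big(1+O(r^{-c})\big).$$

**Theorem 2.2 (Survival probability).** *There are $c=c(d)>0$ and real numbers $a_0',\dots,a_{d-1}'$ such that, as $t\to\infty$,*

$$S(t)=r_t^{\,b_d+3d/2}\exp\Big(-\frac{d+2}2|B|r_t^d+\sum_{i=0}^{d-1}a_i'r_t^i\Big)\big(1+O(t^{-c})\big).$$

**Remark 2.3.** For $d=2$ we have $\zeta_2=-3$ and $\varrho_2=2$, so $b_2=-2$. For $d=3$ we have $\zeta_3=-47/12$ and $\varrho_3=-\pi^2-9/4$, so $b_3=7/6+\pi^2/2$ and

$$S(t)\sim C\,t^{17/15+\pi^2/10}\exp\big(-c_3t^{3/5}+c_2t^{2/5}+c_1t^{1/5}\big).\qquad\Diamond$$

We use the following conventions. The parameter $R$ tends to infinity.

- A quantity is *negligible* if it is $O(R^{-l})$ for every $l$. We write $X\approx Y$ if $X-Y$ is negligible.
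- An event holds *w.o.p.* if its complement has negligible probability.
- We write $X\prec Y$ or $X=O_\prec(Y)$ if, for all $\varepsilon,l>0$, we have $|X|\le R^\varepsilon Y+R^{-l}$ for large $R$.

Constants $c,C>0$ may change from line to line. By *interpolation* we mean the Landau–Kolmogorov inequality on a unit ball,

$$\|\partial^kf\|_\infty\le C_m\|f\|_\infty^{1-k/m}\big(\|f\|_\infty+\|\partial^mf\|_\infty\big)^{k/m}.$$

## 3. Obstacles in a slab

### 3.1. The model

Fix $\beta\in(0,1)$ and let $H\ge R^\beta$. Let $\Sigma$ be a flat torus of side $L$ or a sphere of radius $L$, of dimension $n=d-1$, where $H\le L\le R^{O(1)}$. We write $z=(x,y)$ for the points of the slab $\Omega=\Sigma\times(-H,2H)$.

A *model* consists of a symmetric matrix field $A(z)$, an intensity $\nu(x)$, boundary values $g(x)$, and obstacle profiles

$$W_{z'}(z)=q(z)\,W\big(K(z',z)(z-z')\big),$$

with $q$ scalar and $K$ a matrix. The coefficients are given for $|y|\le3H$. On a sphere they are read in normal coordinates on caps of radius $H$. This form of the profiles is preserved by smooth changes of variables.

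Put $\theta=(A-I,\nu-1,q-1,K-I)$, and let $\|\cdot\|_k$ be the $C^k$ norm with lengths measured in units of $H$. The model has *type* $(\rho,\rho')$ if $\|\theta\|_k\prec\rho$ for every $k$ and $\|g/H-1\|_3\prec\rho'$. All models have type $(R^{-\beta},R^{-\beta})$. A *direction of size* $\rho$ is a pair $(\dot\theta,\dot g)$ with $\|\dot\theta\|_k\prec\rho$ for every $k$ and $\|\dot g\|_3\prec\rho H$. The *flat* model is the torus model with $\theta=0$ and $g=H$.

Choose $r_0$ such that each $W_z$ is supported in $B_z=B(z,r_0-1)$. Under $\mathbb P$, the obstacles have intensity $\nu$ above the *floor* $y=-H+r_0$. With $V=\sum_{z\in\omega}W_z$ and $U=\nu1_{\{y>H\}}$, put

$$\mathcal E(v)=\int_\Omega A\nabla v\cdot\nabla v+(V+U)v^2 .$$

Let $\Lambda_\omega(\phi)$ be the minimum of $\mathcal E$ over functions equal to $\phi$ on the bottom and to zero on the top. We write $\Lambda_\omega(\phi,\phi')$ for the associated bilinear form. Put $E(\omega)=\Lambda_\omega(g)$, with minimiser $v=v_\omega$, and let $f=-\partial_yv|_{y=-H}$. The Gibbs measure and the free energy are

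$$d\mu=\frac{e^{-E}\,d\mathbb P}{\mathbb E e^{-E}},\qquad F=\log\mathbb Ee^{-E}+(H-r_0)\int_\Sigma\nu .$$

We write $\langle\cdot\rangle$ for expectation under $\mu$.

The maximum principle and the Feynman–Kac formula give the following facts.

- We have $0\le v\le2H$ and $f\ge1/4$. Moreover, $v\approx0$ for $y>3H/2$.
- Adding obstacles decreases $v$ and increases $f$. For $\omega\subset\omega'$, adding the same obstacle to both decreases $v_\omega-v_{\omega'}$.
- A change of the model or of $\omega$ at horizontal distance $\ell$ changes $v$ by $O(He^{-c\ell/H})$.

By Green's identity,

$$D_z(\omega):=E(\omega\cup\{z\})-E(\omega)=\int W_z\,v_\omega\,v_{\omega\cup\{z\}}.$$

This is nonnegative and decreasing in $\omega$. More precisely, for $\omega\subset\omega'$,

$$0\le D_z(\omega)-D_z(\omega')\le\int W_z\,(v_\omega^2-v_{\omega'}^2).\tag{3.1}$$

We use the FKG–Holley–Preston theorem [GK97] for point processes with positive densities. It gives positive association when the conditional intensity is increasing. It also gives stochastic domination between two processes whose conditional intensities are ordered on ordered configurations. Here the conditional intensity is $\nu e^{-D_z}$. Thus $\mu$ is positively associated and dominated by $\mathbb P$, and its conditional laws increase with the configuration conditioned on.

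Call $\omega$ *regular* if every unit ball in the relevant region contains $O(\log R)$ obstacles. This holds w.o.p. All functionals below, and their derivatives with respect to parameters, are bounded by polynomials in $R$ and the number of obstacles. Events of negligible probability may therefore be ignored in expectations.

For regular $\omega$, Harnack's inequality on the scale $(\log R)^{-1/2}$ shows that $v$ varies by a factor $R^{o(1)}$ over bounded distances, away from the top. In particular, $e^{-D_z}\approx0$ for $z$ on the floor. We also use the Poincaré inequality

$$\int_{B_z}\phi^2\le C\int_{B_z}|\nabla\phi|^2+W_z\phi^2.\tag{3.2}$$

### 3.2. Monotonicity and locality

The first lemma controls the effect of adding obstacles by the change in the flux $f$.

**Lemma 3.1.** *Let $\varepsilon>0$ and $\ell\ge HR^\varepsilon$, and let $a\colon\Sigma\to(0,1]$ be smooth with $|\nabla a|\le a/\ell$. For regular $\omega\subset\omega'$ put $u=v_\omega$, $v=v_{\omega'}$ and $\mathcal D=H\int a(f_{\omega'}-f_\omega)$. Then*

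$$\int a\Big[|\nabla(u-v)|\big(|\nabla u|+|\nabla v|\big)+\frac{u^2-v^2}{H^2}\Big]+\sum_{z\in\omega}\int_{B_z}a(u^2-v^2)+\sum_{z\in\omega'\setminus\omega}\int_{B_z}av^2\prec\mathcal D.$$

**Proof.** Put $\vartheta_0=e^{-\log^2R}$ and $\vartheta=1-v/u+\vartheta_0$. The field $X=-u^2A\nabla\vartheta$ has divergence $(V_{\omega'}-V_\omega)uv\ge0$ and vanishes on the top. Its outward flux through the bottom, weighted by $a$, is comparable to $\mathcal D$. Define

$$I_0=\int a\vartheta u^2,\qquad I_1=\int a\vartheta(|\nabla u|^2+V_\omega u^2),\qquad I_2=\int \frac{au^2|\nabla\vartheta|^2}{\vartheta},\qquad I_3=\int a\operatorname{div}X.$$

Poincaré's inequality on vertical lines, applied to $u\sqrt\vartheta$, gives $I_0\le CH^2(I_1+I_2)$.

We test $\operatorname{div}X$ against $a$ and against $a\log(\vartheta/\vartheta_0)$, which vanishes on the bottom. We also test the equation for $u$ against $a\vartheta u$. Up to negligible terms, this gives

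$$\begin{aligned}I_3&\le C\mathcal D+C\ell^{-1}\sqrt{I_0I_2},\\ I_2&\le C(\log R)^2\big(I_3+\ell^{-1}\sqrt{I_0I_2}\big),\\ I_1&\le C\sqrt{I_1I_2}+C\ell^{-1}\sqrt{I_0I_1}.\end{aligned}$$

The terms containing $\ell^{-1}$ can be absorbed. Hence $H^{-2}I_0+I_1+I_2+I_3\prec\mathcal D$.

Now $|\nabla(u-v)|\le\vartheta|\nabla u|+u|\nabla\vartheta|$ and $u^2-v^2\le2\vartheta u^2$, which bounds the first integral in the lemma. The first sum is bounded by applying (3.2) to $u\sqrt\vartheta$. By Harnack's inequality, the last sum is $\prec\int a(V_{\omega'}-V_\omega)v^2\le I_3$. ∎

For $a=1$, the quantity $\mathcal D$ is comparable to $E(\omega')-E(\omega)$.

Let $\mathcal L_a$ denote the derivative obtained by moving every obstacle upwards with speed $a(x)$. Put $Y_a=-\mathcal L_aE$. We omit the index when $a=1$.

**Lemma 3.2.** (i) *For smooth, polynomially bounded functionals $G$,*

$$\langle\mathcal L_aG\rangle+\Big\langle\Big(Y_a-\int a\nu\Big)G\Big\rangle\approx0.\tag{3.3}$$

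*This also holds conditionally on a regular configuration over a set where $a=0$.*

(ii) *In the setting of Lemma 3.1, $\mathcal D\le CH\big(Y_a(\omega')-Y_a(\omega)\big)$ up to a negligible term.*

**Proof.** (i) The motion preserves the Poisson intensity and displaces the floor. Differentiating $\mathbb E[Ge^{-E}]$ along the motion shows that the left side of (3.3) equals $-\int a\nu\,\langle G(\omega\cup\{z\})e^{-D_z}\rangle\,dx$, with $z$ on the floor. This is negligible.

(ii) Multiply the equation for $v$ by $2a\,\partial_yv$ and integrate by parts. Put $\mathsf t=A_{yy}(\partial_yv)^2-A_{xx}\nabla_xv\cdot\nabla_xv$ and $\mathsf R_{z'}=a(x')\partial_{y'}W_{z'}+a(x)\partial_yW_{z'}$. We obtain

$$\begin{aligned}Y_a={}&\int_{y=-H}a\mathsf t-\int_{y=2H}a\mathsf t-\int_{y=H}a\nu v^2\\&+\int_\Omega\Big[2\,\partial_yv\,\nabla a\cdot A\nabla v-a\,\partial_yA\nabla v\cdot\nabla v-\sum_{z'\in\omega}\mathsf R_{z'}v^2\Big].\end{aligned}\tag{3.4}$$

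When $\omega$ is replaced by $\omega'$, the first term increases by at least $c\mathcal D/H$, because $f\ge1/4$. The next two terms, with their signs, also increase. The coefficients in the last integral are $\prec a(\ell^{-1}+R^{-\beta}H^{-1})$. By Lemma 3.1, this integral changes by $o(\mathcal D/H)$ plus a negligible term. ∎

**Proposition 3.3 (Locality).** *Fix $\varepsilon>0$. Let $I\subset\Sigma$, and let $I'$ be its $HR^\varepsilon$-neighbourhood. Up to negligible total variation, the law of the obstacles over $I$ depends only on the model over $I'$, and is unchanged by conditioning on a regular configuration outside $I'$.*

*Moreover, $F=\int_\Sigma\mathsf f(x)\,dx$, where up to a negligible error $\mathsf f(x)$ depends only on the model within distance $HR^\varepsilon$ of $x$.*

**Proof.** Let $I''$ be the $\frac12HR^\varepsilon$-neighbourhood of $I$. Let $\omega$ have the law $\mu$ conditioned to be empty outside $I''$. Let $\omega'$ have the law $\mu$ conditioned on any regular configuration there. Couple them so that $\omega\subset\omega'$.

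For $x_0\in I$, take $\ell=HR^{\varepsilon/2}$ and a smooth weight $a\asymp\exp(-\operatorname{dist}(\cdot,x_0)/2\ell)$. Cutting $a$ off inside $I''$ changes $Y_a$ negligibly. Thus (3.3), with $G=1$, shows that $Y_a(\omega)$ and $Y_a(\omega')$ have the same mean up to a negligible error. By Lemma 3.2(ii), the mean of $\mathcal D$ is negligible.

By Mecke's formula, the mean density of obstacles at $z$ is the mean of $\nu e^{-D_z}$. By (3.1) and Lemma 3.1, the expected number of points of $\omega'\setminus\omega$ within horizontal distance $H$ of $x_0$ is therefore negligible. Hence $\omega$ and $\omega'$ agree over $I$ w.o.p. The law of $\omega$ is determined by $\nu$ and the $D_z$ over $I''$, and these depend negligibly on the model outside $I'$. This proves the first assertion.

The same argument applies uniformly when the Poisson intensity is multiplied by $\tau\in[0,1]$. The second assertion then follows from

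$$\log\mathbb Ee^{-E}=-E(\emptyset)+\int_0^1d\tau\int\nu\,\big(\langle e^{-D_z}\rangle_\tau-1\big)\,dz,$$

since $E(\emptyset)$ is the integral over the bottom of $g$ times the conormal derivative of $v_\emptyset$. ∎

### 3.3. Position of the interface

Put $\mathcal E_0(\phi)=\int|\nabla\phi|^2+\int_O\phi^2$, where $O=\bigcup_{z\in\omega}B_z$. Applying (3.2), with slightly larger balls, to a separated subfamily of the obstacles gives $\mathcal E_0\le C\mathcal E$.

Call $\omega$ *$w$-rigid* if it is regular, $O$ does not meet $\{y<-w\}$, and

$$\|\phi\|_2^2\le w^2(\log R)^{-6}\mathcal E_0(\phi)\qquad\text{for all }\phi\in H_0^1(\{w/4<y<w\}).$$

Call a model *stratified* if $\nu=1$ and $A=\operatorname{diag}(A_1(y)I,A_2(y))$ relative to the product metric, where $A_2$ is nondecreasing and $A_2(0)=1$. For such a model put

$$v_0(y)=\int_y^0A_2^{-1},\qquad M_0=v_0(-H),\qquad \mathsf m=1-1/A_2.$$

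Let $v\ge0$ equal $M_0+\gamma(x)$ on the bottom and zero on the top. Put $\chi=1_{\{v>0\}}-1_{\{y<0\}}$. Expanding a square gives

$$\mathcal J(v):=\int|\nabla v|_A^2+\int\chi=\int_\Sigma(M_0+2\gamma)+e+\int\chi\mathsf m,\qquad e=\int_{v>0}|\nabla(v-v_0)|_A^2.\tag{3.5}$$

Here $|\xi|_A^2=A\xi\cdot\xi$, and $\chi\mathsf m\ge0$. Furthermore,

$$\int|\chi|\le C\big(\|\gamma\|_\infty|\Sigma|+\sqrt{e|\Omega|}\big),\qquad\int|y\chi|\le C\big(\|\gamma\|_\infty^2|\Sigma|+He\big).\tag{3.6}$$

To see this, let $e_x$ be the contribution to $e$ of one vertical line. By Cauchy–Schwarz, the first zero of $v$ on that line is within $C(|\gamma|+\sqrt{He_x})$ of $y=0$. The integral of $\partial_yv$ over the rest of $\{v>0\}$ vanishes, so this remaining set has length at most $Ce_x$.

**Lemma 3.4.** *There is $c_1=c_1(d)\in(0,\frac1{10})$ with the following property. Let $\beta'\in(0,1)$ and $\alpha=c_1\beta'$, and suppose that $H\ge R^{\beta'}$ and $L\le HR^\alpha$. Suppose that $A,\nu,g/H$ are uniformly within $O_\prec(R^{-\beta'})$ of those of a stratified model with $g=M_0$. Then, w.o.p., $\omega$ is $w$-rigid for all $w\in[HR^{-2\alpha},H/10]$. This remains true after a change of coordinates that is $O_\prec(R^{-\beta'})$-close to the identity in $C^1$, in units of $H$.*

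**Proof.** *Step 1: Coarse graining.* Divide $\Omega$ into cells uniformly bi-Lipschitz to cubes of side $H^{1/(d+2)}$. Call a cell *vacant* if it has no obstacle at distance more than $r_0$ from its boundary. Let $\mathcal V$ be the union of the vacant cells. Poincaré's inequality in the other cells, and Sobolev's inequality for $\phi^2$, give

$$\int_{\mathcal V^c}\phi^2\le CH\mathcal E_0(\phi),\qquad\int_Z\phi^2\le C|Z|^{1/d}\big(H\|\nabla\phi\|_2^2+H^{-1}\|\phi\|_2^2\big)\tag{3.7}$$

for every measurable set $Z$.

Put $\epsilon=H^{-1/(d+2)}+R^{-\beta'}$. Independence of the cells gives $\log\mathbb Ee^{|\mathcal V|}\prec\epsilon|\Omega|$. Emptying $\{y<r_0\}$ gives $F\ge-M_0|\Sigma|-O_\prec(\epsilon|\Omega|)$. Hence, w.o.p. under $\mu$,

$$E+|\mathcal V|-H|\Sigma|\le M_0|\Sigma|+O_\prec(\epsilon|\Omega|).$$

Let $v^*=(v-H^{3/4})_+$. By (3.7),

$$|\{v^*>0\}\setminus\mathcal V|\le CH^{-1/2}E.\tag{3.8}$$

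Applying (3.5) to $v^*$, we get $e+|\mathcal V\setminus\{v^*>0\}|\prec\epsilon|\Omega|$. By (3.6), if $c_1$ is small,

$$|\mathcal V\,\triangle\,\{y<0\}|\le H^dR^{-c\beta'}.$$

Now (3.7) gives $\|\phi\|_2^2\le H^2R^{-6\alpha}\mathcal E_0(\phi)$ for $\phi\in H_0^1(\{0<y<2H\})$. Also, by regularity, at most $H^dR^{-c\beta'}$ obstacles lie below $y=r_0$.

*Step 2: There are no obstacles below the interface.* By the multivariate Mecke formula, the probability that some $k$-point set $\xi\subset\omega$ has $E(\omega)-E(\omega\setminus\xi)>k\log^2R$ is at most $(C|\Omega|)^ke^{-k\log^2R}$. Thus, w.o.p., no such set exists.

Put $s=HR^{-4\alpha}$ and $\Omega_i=\{-H<y<-is\}$. Let $\xi_i$ consist of the $N_i$ obstacles whose balls meet $\Omega_i$. Let $u_i$ equal $v$ outside $\Omega_i$ and solve the equation without obstacles in $\Omega_i$. Removing $\xi_i$ and replacing $v$ by $u_i$ lowers the energy by at least $cG_i$, where

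$$G_i=\frac sH\|\nabla(u_i-v)\|_2^2+\int_{\Omega_i}Vv^2.$$

The factor $s/H$ is included for later use. Thus $G_i\le N_i\log^3R$.

We have $u_i\ge cs$ on the balls of $\xi_{i+1}$. So (3.7) gives

$$s^2N_{i+1}\prec\int_{\Omega_i}Vv^2+HN_{i+1}^{1/d}\|\nabla(u_i-v)\|_2^2 .$$

Consequently,

$$G_i\le N_i\log^3R\quad\Longrightarrow\quad(N_{i+1}/H^d)^{1-1/d}\prec(H/s)^3\,N_i/H^d.\tag{3.9}$$

Since $N_0/H^d\le R^{-c\beta'}$, for small $c_1$ this yields $N_{i+1}/H^d\le(N_i/H^d)^{1+1/(2d)}$. Hence $N_i=0$ after a bounded number of steps. Both conclusions leave room for the stated changes of coordinates. ∎

Let $\bar\Lambda,\bar E,\bar v$ be defined like $\Lambda,E,v$, but with no obstacles and a Dirichlet wall at $y=0$. We extend $\bar v$ by zero.

**Lemma 3.5.** *Let $\omega$ be $w$-rigid, with $1\le w\le H/10$. Then $v\approx0$ for $y\ge w/2$, and $|v-\bar v|\le Cw$. For $\phi$ polynomially bounded in $C^3$,*

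$$\Lambda_\omega(\phi)\approx\big(1+O(w/H)\big)\bar\Lambda(\phi).$$

*Every derivative of $E-\bar E$ in directions of size one is $\prec|\Omega|w/H$.*

**Proof.** Agmon's exponentially weighted energy estimate in $\{w/4<y<w\}$ shows that polynomially bounded solutions are negligible near $y=w/2$. The maximum principle extends this upwards. Thus, up to negligible errors, $v$ and $\Lambda_\omega$ lie between their counterparts for walls at $y=\pm w$. This proves the first three claims.

These claims also hold for the same $\omega$ in all models within distance $R^{-\varepsilon}$, for any $\varepsilon>0$. By (3.2) and regularity, each derivative of the form $\mathcal E$ is $\prec\mathcal E$. Hence each derivative of $E$ and of $\bar E$ is $\prec|\Omega|$. Interpolation gives the last claim. ∎

From now on $\alpha=c_1\beta$. Suppose that $L\le HR^\alpha$, and let $\Phi$ be a change of coordinates as in Lemma 3.4 which is the identity for $|y|\ge3H/4$. Pull back $A$ and the profiles by $\Phi$. Suppose that the resulting model is again of our standing type, and that $\Phi$ maps its intensity to $\nu$ on $\{|y|\le H/2\}$. Then its free energy is

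$$F^\Phi\approx F+\int\nu\,\big(1_{\Phi\{y<0\}}-1_{\{y<0\}}\big),\tag{3.10}$$

and the moments of $\Lambda_\omega$ change negligibly. Indeed, both expectations may be restricted to rigid configurations. There, only obstacles with $|y|<H/2$ affect the energy, and the probabilities of the empty lower regions differ by the stated factor.

### 3.4. Fluctuations

In this subsection $\Sigma$ is a torus, $\nu=1$ and $L\le HR^\alpha$. *Rigid* means $w$-rigid with $w=HR^{-2\alpha}$. Fix a smooth $\zeta$ supported in $(-\frac34,\frac34)$ and equal to one on $[-\frac23,\frac23]$.

Let $\mathsf k=\sqrt{-\Delta_x}$. For $\|\dot g\|_3\le H$ define

$$\tilde u=\frac{\cosh(y\mathsf k)}{\cosh(H\mathsf k)}\dot g,\qquad\xi=\tilde u(\cdot,0),\qquad\psi[\dot g]=\zeta(y/H)\Big(-y\nabla\xi,\ \xi+\frac{y^2}2\Delta\xi\Big).\tag{3.11}$$

The field $\psi$ is divergence free for $|y|\le2H/3$, and its symmetrised gradient is $O(|y|/H)$. Thus it bends the interface without straining it. The *bending direction* consists of $\dot g$ together with the variation $\dot\theta$ obtained by pulling the flat model back along $\psi$.

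**Lemma 3.6.** (i) *If $|G(\omega')-G(\omega)|\prec C_G\big(E(\omega')-E(\omega)\big)$ for all rigid $\omega\subset\omega'$, then $G-\langle G\rangle\prec C_G|\Omega|^{1/2}$ w.o.p.*

(ii) *The derivative $\dot E$ in a direction of size one satisfies $\dot E-\langle\dot E\rangle\prec|\Omega|^{1/2}$ w.o.p.*

(iii) *In a bending direction, $\dot E-\langle\dot E\rangle\prec R^{-\alpha}|\Omega|^{1/2}$ w.o.p.*

**Proof.** (i) Let $E_s$ be the energy pulled back by $y\mapsto y+s\zeta(y/H)$, where $|s|\le1$. By (3.10) and Markov's inequality, $E-E_s\le s|\Sigma|+\log^2R$ w.o.p. On rigid configurations, $E-E_s=sY+O_\prec(s^2|\Omega|/H^2)$. Taking $s=\pm H|\Omega|^{-1/2}$ gives

$$Y-|\Sigma|\prec|\Omega|^{1/2}/H\qquad\text{w.o.p.}\tag{3.12}$$

Put $G'=G+R^\varepsilon C_GE$. Up to negligible errors, $G'$ is increasing on rigid configurations, and by Lemma 3.2 its increments are at most $CR^\varepsilon C_GH$ times those of $Y$.

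Suppose that $\{G'\le b\}$ and $\{G'\ge b'\}$ both have probability at least $R^{-l}$. Intersect them with the rigid set, and take the downward and the upward closure, respectively. By positive association, the laws conditioned on these two events can be coupled so that $\omega\subset\omega'$. Both configurations are still rigid and satisfy (3.12) w.o.p. Hence $b'-b\le O_\prec(R^\varepsilon C_G|\Omega|^{1/2})$. Taking $b$ or $b'$ to be a median proves concentration of $G'$. Subtracting the case $G=0$ proves (i).

(ii) The derivative is $\int(\dot A\nabla v\cdot\nabla v+\dot Vv^2)$ plus twice the integral of $\dot g$ against the conormal flux. By Lemma 3.1, we may take $C_G=1$.

(iii) Put $w_1=HR^{-\alpha}$ and $\dot v=\tilde u-\psi_y$. Let $\chi(y)$ be a cutoff equal to one below $-2w_1$ and to zero above $-w_1$. On rigid configurations,

$$\dot E=\int\dot A\nabla v\cdot\nabla v+\dot Vv^2+2A\nabla v\cdot\nabla(\chi\dot v).$$

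Pulling back the harmonic function $-y+s\tilde u$ shows that $X=\nabla\dot v-\dot Ae_y$ is divergence free in $\{y<0\}$. Also $\dot v=O(y^2/H)$, and $\nabla\dot v$ and $X$ are $O(|y|/H)$.

Take $u,v,\mathcal D$ as in Lemma 3.1, with $a=1$. In $\{|y|<2w_1\}$, the coefficients $\dot A$ and $\dot W_z$ are $\prec R^{-\alpha}$. For $\dot W_z$ this uses that $W$ is radial, so that infinitesimal rotations have no effect. Above this layer the solutions are negligible.

Below $-w_1$, Lemma 3.5 and gradient estimates show that $\nabla u$ and $\nabla v$ equal $-e_y+O_\prec(R^{-\alpha})$. In particular, $\int_{y<-w_1}|\nabla(u-v)|\prec\mathcal D$. Thus Lemma 3.1 gives

$$\dot E(\omega)-\dot E(\omega')=2\int_{y<-w_1}X\cdot\nabla(u-v)+O_\prec(R^{-\alpha}\mathcal D).$$

The integral equals $\int_{y=-w_1}X_y(u-v)$, which is also $\prec R^{-\alpha}\mathcal D$. Now apply (i). ∎

Let $\mathfrak d=|\nabla\bar v|_A^2-1$, evaluated on the wall $y=0$. This is the defect in the free boundary condition.

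**Lemma 3.7.** *In a model of type $(\rho,\rho)$, with $\xi$ as in (3.11),*

$$\partial_gF[\dot g]=-\partial_g\bar E[\dot g]+\int_\Sigma\mathfrak d\,\xi+O_\prec\big(\rho R^{-\alpha}|\Omega|+H^{-d}|\Omega|^{3/2}\big).\tag{3.13}$$

*In the flat model, $\langle f\rangle-1\prec H^{-d}|\Omega|^{1/2}$.*

**Proof.** In the flat model, (3.3), (3.4) and translation invariance give $\langle f^2\rangle\approx1$. For rigid $\omega\subset\omega'$, the function $v_\omega-v_{\omega'}$ is nonnegative and harmonic below $-H/2$, and vanishes on the bottom. By the boundary Harnack inequality, Lemma 3.6(i) applies to $f(x)$ with $C_G=H^{-d}$. This proves the last claim, and hence (3.13) for the flat model.

In general, let $E_s$ be the energy with boundary values $g+s\dot g$, pulled back by the flow of $\psi$. By (3.10) and interpolation, $\partial_gF[\dot g]\approx-\langle\partial_sE\rangle-\int\xi$. Hadamard's formula gives

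$$\partial_s\bar E=\partial_g\bar E[\dot g]-\int(1+\mathfrak d)\xi.$$

It therefore remains to bound $\langle\partial_sE\rangle-\partial_s\bar E$. Along the segment from the flat model to the given one, parametrised by $\tau$, its derivative is

$$\langle\partial_\tau\partial_s(E-\bar E)\rangle-\operatorname{Cov}(\partial_\tau E,\partial_sE).$$

The $s$-direction differs from the bending direction by a direction of size $\rho$. By Lemmas 3.5 and 3.6, the displayed expression is $\prec\rho R^{-\alpha}|\Omega|$. ∎

## 4. Smoothness of the free energy

Call a function on a unit ball, or on a product of unit balls, *tame* if there is a $C$, independent of $m$, such that its $m$-th derivative is $\prec R^C$ for every $m$. By polarisation, this can be tested on segments. Call the function *moderate* if $C$ may depend on $m$. Our free energies and moments are moderate functions of the parameters. Interpolation gives three rules.

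- If a tame function is bounded by $b$, then all its derivatives are $\prec b$.
- A moderate, negligible function has negligible derivatives.
- A moderate function is tame if, for every $l$, it is within $R^{-l}$ of a tame function.

A *path of type* $(\rho,\rho')$ is a family of models indexed by $s\in[-1,1]$ such that $\theta_s$, $g_s/H-1$ and all their $s$-derivatives satisfy the bounds defining this type. Fix $\varepsilon_0>0$, to be chosen below, and consider the following statement.

> $\mathsf P(H,\rho,\rho')$: Along every path of type $(\rho,\rho')$, on every torus with $HR^{\varepsilon_0}\le L\le R^2$, the free energy is tame. So is every moment $\langle\prod_i\Lambda_\omega(\phi_i,\phi_i')\rangle$ of fixed order whose test functions are polynomially bounded in $C^3$.

**Proposition 4.1 (Smoothness).** *Fix a small $\delta>0$ and take $\beta=\delta/(8d)$. For a suitable $\varepsilon_0<\delta/10$, the statement $\mathsf P(R^{1-\delta},R^{-\delta/3},R^{-\delta/3})$ holds.*

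Lemma 3.6(ii) alone would only allow perturbations of size about $H^{-d/2}$. The point of the following lemmas is that the allowed size need not shrink as $H$ grows.

**Lemma 4.2.** *It suffices to verify $\mathsf P(H,\rho,\rho')$ for $L=HR^{\varepsilon_0}$ and $\nu=1$.*

**Proof.** On this torus, a map that equals $y\mapsto y/\nu(x)$ for $|y|\le H/2$ reduces the intensity to one. It preserves the type of the path, and (3.10) applies.

On a larger torus, take a partition of unity on the scale $H$, and change the model from parameter $0$ to parameter $s$ one piece at a time. By Proposition 3.3, each increment of $F$ equals, up to a negligible error, the same increment on the small torus, with the coefficients cut off far from that piece. There are polynomially many increments, and each is tame.

For the moments, decompose the test functions by the same partition and pass to joint cumulants. By Proposition 3.3, a cumulant is negligible unless all the supports lie within distance $HR^{\varepsilon_0/2}$ of one another. In that case it can be computed on the small torus. ∎

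**Lemma 4.3 (Initial scale).** *Let $H_0=R^{\delta/(2d)}$, $\rho=H_0^{-d/2}R^{-d\varepsilon_0}$ and $\rho'=\rho R^{\alpha/2}$, where $\varepsilon_0\le\alpha$. Then $\mathsf P(H_0,\rho,\rho')$ holds.*

**Proof.** We use Lemma 4.2, so that $\rho|\Omega|^{1/2}\le1$. Pull back the model with parameter $s$ by the time-one flow of $\psi[g_s-H_0]$. By (3.10), it suffices to treat the resulting path.

Each $s$-derivative of this path is the sum of a bending direction of size $\rho'$ and a direction of size $\rho+\rho'^2$. By Lemma 3.6, the corresponding first variation of $E$ differs from its mean by

$$O_\prec\big((\rho'R^{-\alpha}+\rho+\rho'^2)|\Omega|^{1/2}\big)=O_\prec(1)\qquad\text{w.o.p.}$$

The other terms in the chain rule for $\partial_s^mE$ contain at least two directions of size $\rho'$. By Lemma 3.5, they are deterministic up to $O_\prec(\rho'^2R^{-2\alpha}|\Omega|)=O_\prec(1)$.

Thus every $\partial_s^mE$ with $m\ge1$ has fluctuations $\prec1$ and mean $\prec|\Omega|$. A product $G$ of entries of $\Lambda_\omega$ has all its $s$-derivatives $\prec R^C$ w.o.p., as in the proof of Lemma 3.5. The derivatives of $F$ are sums of joint cumulants of derivatives of $E$. Those of $\langle G\rangle$ contain, in addition, one derivative of $G$. Hence $F$ and $\langle G\rangle$ are tame. ∎

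**Lemma 4.4 (Change of scale).** *There is $C_*=C_*(d)$ with the following property. Let $\varepsilon_0\le\varepsilon\le\alpha/C_*$, and let $4H\le H_+\le\min(HR^\varepsilon,R)$. Suppose that*

$$\max\big(\rho,R^{C_*\varepsilon}H^{-d/2}\big)\le\rho'\le R^{-\beta}.$$

*Then $\mathsf P(H,\rho,\rho')$ implies $\mathsf P(H_+,\rho,\rho)$.*

**Proof.** Take a path of type $(\rho,\rho)$ and depth $H_+$, with $\nu=1$ and $L=H_+R^{\varepsilon_0}$. We mark its quantities with a plus sign. In factors $R^{C\varepsilon}$, the constant $C$ depends only on $d$.

*Step 1: Cutting the slab.* In the flat model, displacing the wall by $h(x)$ changes the defect by $-2\mathsf k\coth(H_+\mathsf k)h$ to first order. We therefore put

$$h=\frac{\tanh(H_+\mathsf k)}{2\mathsf k}\,\mathfrak d^+.$$

The multiplier has an integrable kernel. By Schauder estimates, $h/H_+$ and all its $s$-derivatives are $\prec\rho$ in every scaled $C^k$ norm. The solution with a wall at $y=h(x)$ has defect $\prec\rho^2$. Let $\bar g$ be its trace on the surface $y=h(x)-H$.

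Use $y-h(x)$ as the new vertical coordinate. This preserves volume. Above the cutting surface we obtain a path of models of depth $H$, with boundary values $\bar g$, and *this path again has type $(\rho,\rho)$*.

Let $Q_s(g)$ be the minimal energy without obstacles below the cut, given the values $g$ on it. Let $\mathcal P$ be the space of real trigonometric polynomials with frequencies at most $R^\varepsilon/H$. Its dimension is at most $R^{C\varepsilon}$. For $\gamma\in\mathcal P$ put

$$\Theta(s,\gamma)=F_s(\bar g+\gamma)-Q_s(\bar g+\gamma),$$

where $F_s$ is the free energy of the inner model.

*Step 2: The shape of $\Theta$.* By the choice of $\bar g$, the quadratic function $\bar E+Q_s$ is minimal at $\bar g$. Its quadratic part is $(1+O_\prec(\rho))T$, where

$$T=\mathsf k\coth(H\mathsf k)+\mathsf k\coth\big((H_+-H)\mathsf k\big).$$

For $\|\gamma\|_3\le\rho'H$, the defect of the inner model is $2\mathsf k\sinh(H\mathsf k)^{-1}\gamma+O_\prec(\rho'^2)$. Since $\coth-1/(\sinh\cosh)=\tanh$, the main term of (3.13) is, to this order, the gradient of $-|\gamma|^2$, where

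$$|\gamma|^2=\int\gamma\,\big[\mathsf k\tanh(H\mathsf k)+\mathsf k\coth((H_+-H)\mathsf k)\big]\gamma.$$

Choose $\mathsf r=R^{-C\varepsilon}\rho'H^{d/2}$ so that $|\gamma|\le\mathsf r$ implies $\|\gamma\|_3\le\rho'H$. Integrating (3.13), we find on this ball

$$\Theta(s,\gamma)=\Theta(s,0)-|\gamma|^2+\mathsf r^2\Psi(s,\gamma/\mathsf r),\qquad|\Psi|+\mathsf r^{-1}\le R^{-(C_*-C)\varepsilon}.\tag{4.1}$$

By hypothesis $\Psi$ is tame, so all its derivatives are $\prec R^{-(C_*-C)\varepsilon}$. In particular, $\Theta$ is uniformly concave on the ball. It has a maximiser $\gamma_s$ with $|\gamma_s|=o(\mathsf r)$. By the implicit function theorem, all derivatives of $\gamma_s/\mathsf r$ are $\prec1$.

*Step 3: A Gaussian representation.* Let $\mathcal G$ be the event of $w$-rigidity in the new coordinates, with $w=H_+R^{-2\alpha}$. By Lemma 3.4, it holds w.o.p. in the outer model and in each inner model with $|\gamma|\le\mathsf r$.

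On $\mathcal G$, the trace of $v^+$ on the cut is smooth on the scale $H$, so its high frequencies are negligible. Therefore

$$E^+\approx\min_{\gamma\in\mathcal P}\big[\Lambda_\omega(\bar g+\gamma)+Q_s(\bar g+\gamma)\big].$$

The bracket has quadratic part $T_\omega=(1+O(w/H))T$. Given $\omega$, sample $\gamma$ with density proportional to the exponential of minus the bracket. We claim that $|\gamma|\le\mathsf r$ w.o.p. under the resulting joint law.

Assuming the claim, we have, for $G=1$ or any product $G$ of entries of $\Lambda^+_\omega$,

$$\langle G\rangle_+\approx e^{-F^+-\int h}\int_{|\gamma|\le\mathsf r}e^{\Theta(s,\gamma)}\big\langle G\det(T_\omega/\pi)^{1/2};\,\mathcal G\big\rangle_{s,\gamma}\,d\gamma.\tag{4.2}$$

Here $\det T_\omega=(1+o(1))\det T$, because $(w/H)\dim\mathcal P\to0$.

To prove the claim, use Lemma 3.1 and Harnack's inequality for $v^+_\omega-v^+_{\omega'}$ near the cut. They show that Lemma 3.6(i) applies to the values of the trace, with $C_G=H_+^2H^{-d-1}$. Thus $\gamma$ lies w.o.p. within distance $R^{C\varepsilon}$ of $\bar\gamma$, the mean of the projection onto $\mathcal P$ of the trace minus $\bar g$.

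If $|\bar\gamma|\le\mathsf r/2$, the claim holds. On the ball, the density of $\gamma$ is then proportional to $(1+o(1))e^\Theta$, and (4.1) forces $|\bar\gamma|=o(\mathsf r)$. In the flat model, $|\bar\gamma|\le R^{C\varepsilon}$ by the last assertion of Lemma 3.7. Since $\bar\gamma$ varies continuously along the segment from the flat model to the given one, the claim follows.

*Step 4: Conclusion.* On $\mathcal G$, up to negligible errors, the entries of $\Lambda_\omega^+$ are obtained from $\Lambda_\omega|_{\mathcal P}$ by a Schur complement. Expand $T_\omega^{-1}$ and $(\det T_\omega/\det T)^{1/2}$ around $T$. For any $l$, finitely many terms give accuracy $R^{-l}$. By hypothesis, after extracting $\det(T/\pi)^{1/2}$, we may thus replace the expectation in (4.2) by a tame function of $(s,\gamma/\mathsf r)$. For $G=1$ this function is $1+o(1)$.

Substitute $\gamma=\gamma_s+\gamma'$. By concavity, we may restrict to $|\gamma'|\le(\dim\mathcal P)\log R$. There, Taylor's formula and (4.1) show that

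$$\Theta(s,\gamma_s+\gamma')-\Theta(s,\gamma_s)+|\gamma'|^2$$

and all its $s$-derivatives are $\prec R^{-(C_*-C)\varepsilon}|\gamma'|^2$. This tends to zero if $C_*$ is large. Also $\Theta(s,\gamma_s)$ is tame. Hence (4.2) approximates $F^+$ and $\langle G\rangle_+$ by tame functions to any polynomial accuracy. ∎

**Proof of Proposition 4.1.** Put $\varepsilon_1=\alpha/(4C_*)$ and $\varepsilon_0=\varepsilon_1/(C_*+d)$. Start from Lemma 4.3 and apply Lemma 4.4 with $\varepsilon=\varepsilon_1$. This gives $\mathsf P(H_1,\rho,\rho)$ for $H_1=H_0R^{\varepsilon_1}$.

For all $H\ge H_1$ we have $\rho\ge R^{C_*\varepsilon_0}H^{-d/2}$. A bounded number of further applications, with $\varepsilon=\varepsilon_0$, therefore reaches $H=R^{1-\delta}$. Finally, $\rho\ge R^{-\delta/3}$. ∎

## 5. The spherical shell

We choose $c_0>0$ small in terms of $d$, and then $\delta>0$ small in terms of $c_0$. For $r\in[R,5R]$ put

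$$\lambda=j^2/r^2,\qquad H=R^{1-\delta},\qquad\eta=H/r,\qquad w=R^{1-c_0}.$$

On $\mathbb R^d\setminus\{0\}$ use the volume preserving coordinates $x=rz/|z|$ and $y=(|z|^d-r^d)/(dr^{d-1})$. Thus $\Sigma$ is the sphere of radius $r$. Let $u_1$ be the radial solution of $\Delta u_1+\lambda u_1=0$ with $u_1(r)=1$ and $u_1'(r)=0$.

The substitution $u=u_1v$ turns $\int|\nabla u|^2+(V-\lambda)u^2$ over the shell into the energy of a stratified model without the term $U$, plus a boundary term. Here $q=u_1^2$ and $A_2=u_1^2(|z|/r)^{2n}$, so $\mathsf m'(0)=2n/r$.

Let $Q(g)$ be the sum of this boundary term and the minimum of $\int|\nabla u|^2-\lambda u^2$ over the inner ball, given the trace $u_1g$. Put

$$\mathcal H_\omega(g)=\Lambda_\omega(g)+Q(g),\qquad\Theta(g)=F(g)-Q(g).$$

If $\mathcal H_\omega(g)\le0$ for some $g\ne0$, and there are no obstacles below the floor, then the Dirichlet ground state energy of $-\Delta+V$ in $\{y<2H\}$ is at most $\lambda$.

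### 5.1. The second variation

Put $T=\bar\Lambda+Q$. Let $\Gamma=\Lambda^{\rm R}+Q$, where $\Lambda^{\rm R}(\gamma)$ is the minimum of

$$\int_{-H<y<0}|\nabla\tilde u|_A^2+\frac nr\int_{y=0}\tilde u^2$$

over functions equal to $\gamma$ on the bottom.

We expand functions on $\Sigma$ in the basis $r^{1-d/2}Y_{k,i}$, with $Y_{k,i}$ orthonormal on the unit sphere. From now on $|\gamma|$ is the Euclidean norm of the coefficients. Both $T$ and $\Gamma$ are diagonal in this basis.

Consider the radial Helmholtz equation of degree $k$, with radii measured in units of $r$. Let $\phi^I$ be its regular solution with $\phi^I(1)=1$. Let $\phi^D$ and $\phi^R$ have Cauchy data $(0,-1)$ and $(1,-n)$ at radius one. Computing Wronskians gives, for $k\ge1$,

$$T_k=\frac{u_1^2}{\phi^I\phi^D},\qquad\Gamma_k=\frac{u_1^2\,p\,\mathsf s(p)}{\phi^I\phi^R},\qquad T_k-\Gamma_k=\frac{u_1^2}{\phi^D\phi^R},\tag{5.1}$$

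with all functions evaluated on the bottom. The last formula also holds for $k=0$, where $T_0=0$. The quantity $p\,\mathsf s(p)$ vanishes at $k=1$ and increases with $k$, by Sturm comparison. Hence

$$\begin{gathered}\eta T_1=1+O(\eta),\qquad \eta\Gamma_0=-1+O(\eta),\qquad\Gamma_1=0,\\ T_k\asymp k+\eta^{-1}\quad(k\ge1),\qquad\Gamma_k\asymp k\quad(k\ge2).\end{gathered}$$

**Lemma 5.1.** *Let $\rho_*=R^{-1/(6d+12)}$ and $\rho_*\le\rho\le R^{-\delta}$. For $\|\gamma\|_3\le\rho H$,*

$$\Theta(M_0+\gamma)=-\Gamma(\gamma)+O_\prec(\rho^3|\Omega|).$$

**Proof.** Since $T_0=0$, we have $Q(M_0+\gamma)=Q(\gamma)-\int(M_0+2\gamma)$. We must therefore show that $-F$ equals $\int(M_0+2\gamma)+\Lambda^{\rm R}(\gamma)$, up to the stated error.

Let $\tilde u$ attain $\Lambda^{\rm R}(\gamma)$, put $h=\tilde u(\cdot,0)$, and extend $\tilde u$ by $h$ to $y>0$. For $v=(v_0+\tilde u)_+$, the last two terms of (3.5) add up to $\Lambda^{\rm R}(\gamma)+O(\rho^3|\Omega|)$. Emptying a neighbourhood of the support of $v$ gives the lower bound on $F$.

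For the upper bound, recall (3.8) and the bound $\log\mathbb Ee^{|\mathcal V|}\le C|\Omega|H^{-1/(d+2)}$. The truncation by $H^{3/4}$ in (3.8) also costs $O(\rho^3|\Omega|)$. It thus suffices to show, for every $v$ in (3.5), that

$$e+\int\chi\mathsf m\ge\Lambda^{\rm R}(\gamma)-C\rho^3|\Omega|.\tag{5.2}$$

We may assume $e\le C\rho^2|\Omega|$. Then (3.6) gives $\int|\chi|\le C\rho|\Omega|$ and $\int|y\chi|\le C\rho^2H|\Omega|$.

Let $X=A\nabla\tilde u$ for $y<0$, and $X=-(n/r)h\,e_y$ for $y>0$. By the Robin condition, $X$ is divergence free. Therefore

$$\begin{aligned}e&\ge\int_{v>0}2X\cdot\nabla(v-v_0)-A^{-1}X\cdot X\\&=\Lambda^{\rm R}(\gamma)+\frac nr\int h^2+2\int\frac{\chi X_y}{A_2}+O(\rho^3|\Omega|).\end{aligned}$$

Now $2X_y/A_2=-\mathsf m(h)+O(\rho|y|/H+\rho^2)$. Since $\mathsf m$ is increasing,

$$\int\chi\,\big(\mathsf m(y)-\mathsf m(h)\big)\ge\int_\Sigma\int_0^h\big(\mathsf m(y)-\mathsf m(h)\big)\,dy\,dx=-\frac nr\int h^2+O(\rho^3|\Omega|).$$

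Adding these estimates proves (5.2). ∎

Let $\mathcal P$ now consist of the harmonics of degrees $1\le k\le\eta^{-2}$. On caps of radius $HR^{\varepsilon_0}$, the shell model has $\|\theta\|_k\prec R^{-\delta/3}$. By Proposition 4.1 and the telescoping argument of Lemma 4.2, $\Theta$ is tame on the balls of Lemma 5.1, rescaled to unit size. We may therefore differentiate the estimate of that lemma.

Taking $\rho=2R^{-c_0/3}$ gives, in the coefficients of $\gamma\in\mathbb R\oplus\mathcal P$,

$$\big\|\nabla^2\Theta(M_0+\gamma)+2\Gamma\big\|\le R^{-c_0/4}\qquad\text{for }\|\gamma\|_3\le2R^{-c_0/3}H.\tag{5.3}$$

Taking $\rho=\rho_*$ shows that $\Theta$, restricted to constants, has a critical point $M_*=M_0+O_\prec(\rho_*^2H)$, and that $\Theta(M_*)=O(R^{d-c})$. By rotation invariance, the full gradient of $\Theta$ vanishes at $M_*$.

### 5.2. Dependence on the radius

**Lemma 5.2.** *There is a polynomial $P_R$, of degree bounded independently of $R$, such that $\Theta(M_*)=r^{d-1}P_R(1/r)+O(1/R)$ for $r\in[R,5R]$.*

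**Proof.** Call a function *almost polynomial* if, for every $l$, it is within $R^{-l}$ of a polynomial whose degree depends only on $l$.

Keep $H$ fixed, put $\kappa=1/r$, and take constant boundary values $M=H(1+O(\eta))$. In normal coordinates, the coefficients of the shell model are smooth functions of $\kappa z$ and $\kappa z'$. Cut them off to obtain a model on the torus of side $HR^{\varepsilon_0}$. This family is defined through $\kappa=0$, and it has type $(R^{-\delta/3},R^{-\delta/3})$ for $|\kappa|\le R^{-1+\delta/2}$.

Let $\mathsf f(\kappa,M)$ be its free energy density at the origin, as defined in Proposition 3.3. This function is moderate. By locality and rotation invariance, the free energy of the shell satisfies

$$F\approx|\Sigma|\,\mathsf f(\kappa,M).\tag{5.4}$$

Next, identify spheres of nearby radii by dilation. Then $r\partial_rF$ is the derivative of $F$ in a rotation invariant direction $\dot\theta$ of size one. Let $\chi$ be a bump function of radius $H$ on $\Sigma$. Averaging over rotations shows that $r\partial_rF$ is $|\Sigma|/\int\chi$ times the derivative in the direction $\chi\dot\theta$. By locality, the latter may be computed on the torus. Thus

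$$r\partial_rF\approx|\Sigma|\,\mathsf e(\kappa,M).\tag{5.5}$$

By Proposition 4.1, $\mathsf e$ is tame on the rescaled range $|\kappa|\le R^{-1+\delta/2}$, $|M/H-1|\le R^{-\delta/3}$. Our range of parameters is smaller by a power of $R$. On it, $\mathsf e$ is therefore approximated to any polynomial accuracy by its Taylor polynomials $\sum_i\mathsf e_i(M)\kappa^i$, and the $\mathsf e_i$ are almost polynomial.

Equations (5.4) and (5.5) use only Proposition 3.3. They hold for all radii between $R$ and any fixed power of $R$. Hence

$$n\mathsf f-\kappa\partial_\kappa\mathsf f\approx\mathsf e\qquad\text{for }\kappa\in[0,1/R].$$

Differentiating $n$ times at zero shows that $\mathsf e_n\approx0$. Integration of (5.5) therefore produces no logarithm. The constant of integration is almost polynomial in $M$, because $F$ is tame in $M$ at $r=R$. We conclude that $F/|\Sigma|$ is almost polynomial in $(\kappa,M)$ for $r\in[R,5R]$.

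The same holds for $M_0$ and for $Q(M)/|\Sigma|=-M^2/M_0$. It therefore holds for $\Theta/|\Sigma|$ and, by interpolation, for its $M$-derivative. By (5.3), the map

$$M\mapsto M-\frac{H}{2|\Sigma|}\,\partial_M\Theta$$

contracts towards $M_*$ by a factor $O(\eta)$. A bounded number of iterations from $M_0$ gives $M_*$ to any prescribed polynomial accuracy. Hence $M_*$ and $\Theta(M_*)/|\Sigma|$ are almost polynomial in $\kappa$. ∎

**Lemma 5.3.** *Let $\Pi=\prod_{2\le k\le\eta^{-2}}(T_k/\Gamma_k)^{m(p)/2}$. There is a polynomial $P$ of degree at most $d-1$ such that*

$$\log\Pi=P(1/\eta)+\tfrac12(\varrho_d-\zeta_d)\log\eta+O(\eta^{1/2}).$$

**Proof.** Write the radius of the bottom as $re^{-\tau}$. Then $\tau=\eta+O(\eta^2)$ is analytic in $\eta$. In the logarithmic radial variable $s$, after multiplication by $e^{(d/2-1)s}$, the radial equation becomes $\phi''=(p^2-j^2e^{2s})\phi$.

Put $\xi=\tau p$ and rescale $s$ by $\tau$. This shows that $\tau\phi^R/\phi^D=\mathsf D(\xi,\tau)$, where $\mathsf D$ is smooth and positive for $\xi\ge0$ and small $\tau\ge0$. By the Riccati equation, its derivatives grow at most polynomially in $\xi$. By (5.1),

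$$\log(T_k/\Gamma_k)=\log\mathsf D(\xi,\tau)-\log\xi-\log\mathsf s(p).\tag{5.6}$$

For $\xi\ge1$, this is a smooth function of $(\xi,\tau)$. It is $O(e^{-\xi})$ by the last formula in (5.1), so its derivatives decay rapidly, by interpolation. In particular, we may extend the product to all $k\ge2$.

Take a smooth cutoff $\chi(\xi)$, equal to one on $[0,1]$ and supported in $[0,2]$. By Taylor expansion in $\tau$ and the Euler–Maclaurin formula, the sum of $m(p)(1-\chi)$ times (5.6) has an expansion in integer powers of $\tau$, starting with $\tau^{1-d}$. So does the sum of $m(p)\chi\log\mathsf D$.

For the remaining terms, expand $m(p)\log\mathsf s(p)$ in powers of $p$ and apply Mellin inversion. Up to polynomials in $1/\tau$ and errors $O(\tau^{1/2})$,

$$\sum_{k\ge2}m(p)\chi(\tau p)\log(\tau p)=\zeta_d\log\tau,\qquad\sum_{k\ge2}m(p)\chi(\tau p)\log\mathsf s(p)=-\varrho_d\log\tau.$$

The first logarithm comes from the double pole at zero of the Mellin transform of $\chi\log$. The second comes from the term $\varrho_d/p$. ∎

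### 5.3. A local limit theorem

For every $\omega$, the form $\mathcal H_\omega$ is uniformly positive on $\mathcal P$, as comparison with the empty slab shows. Put

$$\mathcal H^*=\min_{\gamma\in\mathcal P}\mathcal H_\omega(M_*+\gamma),$$

and let $\gamma^*$ be the minimiser. On $w$-rigid configurations, Lemma 3.5 gives

$$\mathcal H_\omega|_{\mathcal P}=\big(1+O(w/H)\big)T,\qquad T(\gamma^*)\le C|\Omega|w/H,\qquad\|\gamma^*\|_3\le R^{-c_0/3}H.\tag{5.7}$$

**Lemma 5.4.** *Let $\sigma^2=H|\Sigma|/2$. Take boundary values $g=M_*+\gamma$, where $\gamma\in\mathcal P$ and $|\gamma|\le\eta^{-2d}$. Then $\omega$ is $w$-rigid w.o.p., and*

$$\big\langle e^{\mathcal H^*};\,\mathcal H^*\le0\big\rangle=(2\pi\sigma^2)^{-1/2}\big(1+O(\eta^{1/2})\big).$$

**Proof.** Rigidity follows from Lemma 3.4 with $\beta'=1/(6d+12)$.

Write $\mathcal H=\mathcal H_\omega(g)$. Up to a constant, $\Theta(\sqrt\tau g)$ equals $\log\mathbb Ee^{-\tau\mathcal H}$. Differentiating at $\tau=1$, and using (5.3) and $\nabla\Theta(M_*)=0$, we get

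$$\langle\mathcal H\rangle=O(\eta\sigma),\qquad\operatorname{Var}\mathcal H=\sigma^2(1+O(\eta)).$$

Moreover,

$$\langle\mathcal H-\mathcal H^*\rangle\le C\langle|\nabla_\gamma\mathcal H|^2\rangle=C\big(\Delta_\gamma\Theta+|\nabla_\gamma\Theta|^2+\langle\Delta_\gamma\mathcal H\rangle\big)\le\eta^{-C}.$$

On rigid configurations, moving all obstacles upwards is, up to negligible errors, a pull-back by $y\mapsto y+s\zeta(y/H)$. By Lemma 3.5, we may compute the derivatives by moving a Dirichlet wall instead. For constant data $M$ and a wall at height $s$, the energy is $|\Sigma|M^2/\int_{-H}^sA_2^{-1}$. Using (5.7) for $\mathcal H^*$, we find that, w.o.p. and up to factors $1+O(\eta)$,

$$\mathcal L\mathcal H=-|\Sigma|,\qquad\mathcal L\mathcal H^*=-|\Sigma|,\qquad\mathcal L^2\mathcal H=2|\Sigma|/H.$$

By (3.3), we have $\langle Y\rangle\approx|\Sigma|$, $\operatorname{Var}Y\approx\langle\mathcal L^2\mathcal H\rangle$ and $\operatorname{Cov}(Y,\mathcal H)\approx-\langle\mathcal L\mathcal H\rangle$. Therefore

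$$\operatorname{Var}(Y-2\mathcal H/H)=\frac{|\Sigma|}H\big(2-4+2+O(\eta)\big)=O(\eta|\Sigma|/H).$$

Put $Z=\mathcal H^*/\sigma$ and apply (3.3) to $G=\phi(Z)$, where $\phi$ is bounded and $\phi'$ is polynomially bounded. We obtain

$$\big\langle\phi'(Z)(1+O(\eta))\big\rangle=\langle Z\phi(Z)\rangle+O(\eta^{1/2}).\tag{5.8}$$

Stein's equation $\phi'(u)-u\phi(u)=u_+-(2\pi)^{-1/2}$ has a solution with $\phi$ and $\phi'$ bounded [CGS11]. Hence $\langle Z_+\rangle=(2\pi)^{-1/2}+O(\eta^{1/2})$. The lemma follows by applying (5.8) to smooth approximations of $\phi(u)=\min(e^{\sigma u},1)$. ∎

## 6. Proofs of the main theorems

**Proof of Theorem 2.1.** The proof has five steps. Until the last one, we work on a $d$-dimensional torus of side $\mathsf L\in[R^{10d},R^{40d}]$. Let $\lambda_1<\lambda_2\le\cdots$ be the eigenvalues of $-\Delta+V$, and let $\varphi>0$ be its normalised ground state. Put

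$$\mathsf N(r)=\mathsf L^{-d}\,\mathbb P(\lambda_1\le j^2/r^2).$$

Define $\mathsf N^\circ(r)$ in the same way, with the additional requirement that some ball of radius $r-r^{1-2c_0}$ contains no obstacle.

**Step 1: The clearing is close to a ball.** Define $\mathcal V$ using cells of side about $R^{1/(d+2)}$, so that (3.7) holds with $R$ in place of $H$. Call $\omega$ *good* if it is regular and

$$|\mathcal V|\le|B|r^d\big(1+R^{-1/(2d+4)}\big).$$

By a union bound over sets of cells, the volume condition fails with probability at most $\exp(-|B|r^d-cR^{d-1/(2d+4)})$. The events defining $\mathsf N$ and $\mathsf N^\circ$ are decreasing, and each has probability at least $\exp(-|B|(r+r_0)^d)$. Thus, conditionally on either event, $\omega$ is good w.o.p.; for regularity we use the FKG inequality.

Suppose that $\omega$ is good and $\lambda_1\le\lambda$. We claim that there is a ball $B'=B(z_0,r)$, with normalised Dirichlet ground state $\varphi'$, such that

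$$|\mathcal V\triangle B'|\le R^{d-c},\qquad\|\varphi-\varphi'\|_2\le R^{-c},\qquad\lambda(1-R^{-c})\le\lambda_1\le\lambda<\lambda_2,\tag{6.1}$$

and, for every $\phi$,

$$\int_{(B')^c}\phi^2\le R^{-c}\big(R^2\mathcal E_0(\phi)+\|\phi\|_2^2\big).\tag{6.2}$$

Here $c$ depends only on $d$, and $c_0$ is chosen much smaller.

By (3.7), $\int_{\mathcal V^c}\varphi^2\le C/R$. In each coordinate direction there is a slab of width $r$ without vacant cells. Cutting $\varphi$ off in these slabs changes its Rayleigh quotient by a factor $1+O(R^{-1/2})$, and lets us regard it as a function on $\mathbb R^d$.

The set $G=\{\varphi>R^{-d/2-1/4}\}$ then satisfies $|G\setminus\mathcal V|\le CR^{d-1/2}$. Testing with $(\varphi-R^{-d/2-1/4})_+$ gives $\lambda_1(G)\le\lambda(1+CR^{-1/4})$. The quantitative Faber–Krahn inequality [BDV15] states that

$$|G|^{2/d}\lambda_1(G)-|B|^{2/d}j^2\ge c_d\inf_{B''}\big(|G\triangle B''|/|G|\big)^2,$$

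where $B''$ ranges over balls of volume $|G|$. This proves the first estimate in (6.1). Inequality (6.2) then follows from (3.7).

By (6.2), any normalised function of energy at most $\lambda$ can be cut off just outside $B'$ at a polynomially small relative cost. The spectral gap of the ball shows that it is within $R^{-c}$ of $\pm\varphi'$. This proves the rest of (6.1). Finally, (6.2) and Agmon's estimate show that $\varphi\approx0$ outside $B(z_0,r+R^{1-c})$.

**Step 2: Fixing the centre.** Let $\mathcal C$ be the event that, in the shell centred at the origin, $\omega$ is $w$-rigid, there is no obstacle below the floor, and $\mathcal H^*\le0$. This event implies $\lambda_1\le\lambda$.

For a centre $z$, normalise the trace of $\varphi$ on the bottom of the corresponding shell to have mean $M_*$. Let $\mathbf c(z)\in\mathbb R^d$ be its vector of coefficients of degree one.

If $\omega$ is good and $\mathcal C$ occurs with centre $z$, then $|z-z_0|\le Cw$ by (6.1). In this neighbourhood, (6.1) and interior elliptic estimates give

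$$\nabla\mathbf c=-|B|^{1/2}r^{d/2-1}\big(I+O(\eta)\big),\qquad|\mathbf c(z_0)|=o(r^{d/2-1}w).$$

Thus the centres in it with $|\mathbf c(z)|\le1$ lie within $o(w)$ of $z_0$. They have volume $(1+O(\eta))|B|/\mathsf J$, where $\mathsf J=|B|^{d/2}r^{d(d-2)/2}$.

Conversely, let $\omega$ be good and counted by $\mathsf N^\circ(r+R^{-2d})$. The same estimates for $\mathbf c$ hold, and $\mathcal C$ occurs at all these centres. Indeed, rigidity follows from the empty ball and (6.2). The high harmonics of the trace of $\varphi$ are negligible, so testing with a cutoff of $\varphi$ gives $\mathcal H^*<0$.

Averaging over centres, we obtain

$$(1-C\eta)\,\mathsf N^\circ(r+R^{-2d})\le\frac{\mathsf J}{|B|}\,\mathbb P\big(\mathcal C,\ \text{good},\ |\mathbf c(0)|\le1\big)\le(1+C\eta)\,\mathsf N(r).\tag{6.3}$$

On good configurations in $\mathcal C$, the same test function and (5.7) give

$$|\mathbf c(0)-\gamma_1^*|^2\le C\eta(1+|\mathcal H^*|),\tag{6.4}$$

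where the index denotes the part of degree one.

**Step 3: The Gaussian integral.** Given $\omega\in\mathcal C$, sample $\gamma\in\mathcal P$ with density proportional to $e^{-\mathcal H_\omega(M_*+\gamma)}$. By (5.7),

$$\mathbb P(\mathcal C,\gamma\in d\gamma)=(1+O(\eta))\,e^{-|B|r^d}\prod_{1\le k\le\eta^{-2}}\Big(\frac{T_k}\pi\Big)^{m(p)/2}e^{\Theta(M_*+\gamma)}\big\langle e^{\mathcal H^*};\mathcal C\big\rangle_{M_*+\gamma}\,d\gamma.\tag{6.5}$$

Conditionally on $\omega$, we have w.o.p. $|\gamma_1-\gamma_1^*|\le\eta^{1/3}$ and $\|\gamma\|_3\le\frac32R^{-c_0/3}H$. In this range, (5.3) gives

$$\Theta(M_*+\gamma)=\Theta(M_*)-\Gamma(\gamma)+O(R^{-c_0/4}|\gamma|^2).\tag{6.6}$$

Define

$$\mathsf n(r)=\mathsf J\,(T_1/\pi)^{d/2}\,\Pi\,(2\pi\sigma^2)^{-1/2}\exp\big(-|B|r^d+\Theta(M_*)\big).$$

On either of the events $|\mathbf c(0)|\le1$ and $|\gamma_1|\le2$, good configurations with $\mathcal H^*<-\log^2R$ contribute a negligible multiple of $\mathsf n(r)$. Indeed, by (6.4), they satisfy $e^{\mathcal H^*}\le C\exp(-\frac12\log^2R-|\gamma_1|^2)$, and (6.6) controls the other modes.

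For the remaining configurations, $|\mathbf c(0)-\gamma_1|\le\eta^{1/4}$. We therefore bound the probability in (6.3) by integrating (6.5) over $|\gamma_1|\le1\pm\eta^{1/4}$. By (6.6), the range $|\gamma|>\eta^{-2d}$ contributes negligibly. On the rest, Lemma 5.4 applies, and the error in (6.6) is $O(\eta)$.

In the upper bound, the exceptional values of $\gamma$ that we discarded carry a negligible fraction of the probability in (6.3). In the lower bound, the discarded events have probability at most a negligible multiple of $\mathsf N(r)$. The Gaussian integral thus gives

$$\mathsf N^\circ(r+R^{-2d})\le(1+C\eta^{1/4})\,\mathsf n(r),\qquad\mathsf n(r)\le(1+C\eta^{1/4})\,\mathsf N(r).\tag{6.7}$$

At fixed $H$, the factors $\mathsf J$, $T_1^{d/2}$, $\sigma^{-1}$ and $\Pi$ contribute the power

$$\frac{d(d-2)}2+\frac d2-\frac{d-1}2+\frac{\zeta_d-\varrho_d}2=b_d$$

of $r$. By Lemmas 5.2 and 5.3, there is an $l_0$, independent of $R$, such that

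$$\log\mathsf n(r)=-|B|r^d+b_d\log r+\sum_{i=-l_0}^{d-1}a_i(R)r^i+O(R^{-c}),\qquad r\in[R,5R].\tag{6.8}$$

The sum is $O(R^{d-c})$ and has boundedly many terms. Its derivative is therefore $O(R^{d-1-c})$.

**Step 4: Obstacles inside the clearing.** Let $r\in[R+1,4R]$. Suppose that $\omega$ is good and is counted by $\mathsf N(r)$ but not by $\mathsf N^\circ(r)$. We repeat Step 2 of the proof of Lemma 3.4, with $R$ in place of $H$ and

$$s=R^{1-3c_0},\qquad\Omega_i=B\big(z_0,r-(i+1)s\big),\qquad v=R^{1+d/2}\varphi .$$

Now $u_i$ solves $\Delta u_i+\lambda u_i=0$ in $\Omega_i$. It is superharmonic and dominates $v$, so (6.1) gives $u_i\ge cs$ on the balls of $\xi_{i+1}$. Also $N_0\le R^{d-c}$. Thus (3.9) applies.

If its hypothesis held at every step, then $\Omega_i$ would be empty for a bounded $i$, contrary to our assumption. So for some bounded $i$ we have $k:=N_i\ge1$ and $G_i>k\log^3R$.

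On $H_0^1(\Omega_i)$, the form $\|\nabla\phi\|_2^2-\lambda\|\phi\|_2^2$ is at least $c(s/R)\|\nabla\phi\|_2^2$. After removal of $\xi_i$, the form of $-\Delta+V-\lambda$ at $u_i$ is therefore at most $-cG_i$. Moreover, $\|u_i\|_2^2\le C(R^{d+2}+R^3G_i/s)$. Consequently, $\omega\setminus\xi_i$ is counted by $\mathsf N^\circ(r_k)$, where

$$r_k=r+ckR^{1-d}\log^3R\le r+s.$$

By Mecke's formula, (6.7) and (6.8), these configurations contribute to $\mathsf N(r)$ at most

$$\sum_{1\le k\le R^{d-c}}\mathsf L^{dk}\,\mathsf N^\circ(r_k)\le C\,\mathsf n(r)\sum_{k\ge1}\mathsf L^{dk}e^{-ck\log^3R}.$$

This is a negligible multiple of $\mathsf n(r)$. Hence $\mathsf N(r)=\mathsf n(r)(1+O(R^{-c}))$.

**Step 5: Infinite volume and matching.** On good configurations at most one eigenvalue lies below $\lambda$, and on any configuration at most $C\mathsf L^d$ do. Thus the mean number $N_{\mathsf L}(\lambda)$ of such eigenvalues per unit volume also equals $\mathsf n(r)(1+O(R^{-c}))$.

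Let $N^D$ be the corresponding quantity for a Dirichlet cube of side $\mathsf L_1=R^{10d}$. Dirichlet bracketing gives $N^D\le N$ and $N^D\le(1+O(1/R))N_{\mathsf L_1+2r_0}$. The IMS localisation formula, with cubes overlapping by $R^{5d}$, gives

$$N(\lambda),\ N_{\mathsf L_1^2}(\lambda)\le\big(1+O(1/R)\big)\,N^D(\lambda+CR^{-10d}).$$

By (6.8), this shift of the energy is harmless. Hence (6.8) holds for $\log N(j^2/r^2)$ on $[\frac32R,\frac72R]$.

Compare the formulas for $R$ and $2R$ on their common interval. Equivalence of norms on Laurent polynomials of bounded degree gives

$$|a_i(2R)-a_i(R)|\le CR^{-i-c},$$

where we may assume $c<1$. Let $R$ run through the powers of two. For $i\ge0$, we get $a_i(R)=a_i+O(R^{-i-c})$ for some constant $a_i$. For $i<0$, we get $a_i(R)=O(R^{-i-c})$. Substitution in (6.8) proves the theorem. ∎

**Proof of Theorem 2.2.** Take a torus of side $\mathsf L=r_t^{20d}$. Replacing $\mathbb R^d$ by it changes $S(t)$ by $O(e^{-c\mathsf L^2/t})$. By translation invariance, the survival probability on the torus is

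$$t\int_0^\infty e^{-t\lambda}N^{(1)}(\lambda)\,d\lambda,\qquad N^{(1)}(\lambda)=\mathsf L^{-d}\,\mathbb E\sum_{\lambda_i\le\lambda}\Big(\int\varphi_i\Big)^2\le1,$$

where the $\varphi_i$ are orthonormal eigenfunctions. Step 1 above gives, uniformly for $r\asymp r_t$,

$$N^{(1)}(j^2/r^2)=C_d\,r^dN(j^2/r^2)\big(1+O(r^{-c})\big).$$

Here $C_d$ is the squared integral of the normalised ground state of $B$. Since $N^{(1)}$ is monotone and bounded by one, radii outside $[r_t/C,Cr_t]$ make a relatively negligible contribution when $C$ is large.

Substitute $r=r_tu$. By Theorem 2.1, the exponent becomes $r_t^d\,\Phi(u,1/r_t)$, where $\Phi$ is analytic and

$$\Phi(u,0)=-|B|\big(u^d+\tfrac d2u^{-2}\big).$$

This function has a unique, nondegenerate maximum at $u=1$. The maximal value of $\Phi(\cdot,1/r_t)$ is therefore analytic in $1/r_t$, which gives the polynomial in the theorem.

The factor in front of the exponential contributes $r_t^{b_d+d}$, the measure $t\,d\lambda$ contributes $r_t^d$, and Laplace's method contributes $r_t^{-d/2}$. Their product is $r_t^{b_d+3d/2}$. ∎

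## 7. Discussion

### 7.1. Historical background

Lifshitz [Lif65] explained the low-energy tail by large empty regions. Friedberg and Luttinger [FL75] derived it by path integral methods, and (1.2) was proved in [DV75, Pas77, Nak77]; see [KM07] for a survey. Lubensky [Lub84] studied the fluctuations around the optimal ball by field-theoretic methods and predicted a correction of surface order.

Rigorous work after (1.2) has mostly concerned the geometry of the clearing. Confinement was proved by Sznitman [Szn91], Bolthausen [Bol94] and Povel [Pov99], and the method of enlargement of obstacles [Szn98] gives power-saving errors in the exponent. The closest results that we know of are for the lattice model. There, [DFSX20] and [BC21] show that the range fills a ball, and [DFSX20] bounds its boundary by the surface order times a power of the logarithm. See [BDL26] for a recent account of the literature. A second-order term is known for heavy-tailed profiles [Fuk11], where the mechanism is different. For compactly supported profiles and $d\ge2$, we know of no publication that rigorously identifies a term beyond the first.

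### 7.2. Relation to Luttinger's expansion

As explained in [BHK07], Luttinger's series was justified for smooth functionals on finite state spaces in [BM91], and its leading prefactor was obtained on compact spaces in [BDT95]. The bounds of [BHK07] allow singular functionals, but their error grows at least like the volume of the box. For (1.1), the Hessian alone is not enough: the microscopic boundary layer produces the additional powers in Theorem 2.2. The Gaussian fluctuations of the shape still determine the exponent $b_d$.

Several of our tools have well-known origins.

- Gaussian integrals with a compensating determinant underlie [Lut83, BHK07].
- The coarse graining is in the spirit of [Szn98], and comparisons that remove obstacles are central in [DFSX20]. The iteration (3.9) is De Giorgi's.
- The functional (3.5) is that of Alt and Caffarelli [AC81].
- Controlling general observables by increasing ones follows Newman [New80].
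- Ward identities and changes of variables are used in this way for log-gases and Coulomb gases [Joh98, LS18].

We do not compute the coefficients $a_i$ in closed form, and we do not continue the expansion beyond its constant term. Our proof uses both the smoothness and the rotation invariance of $W$. It does not cover hard obstacles or lattice models.

## References

[AC81] H. W. Alt and L. A. Caffarelli, Existence and regularity for a minimum problem with free boundary. *J. Reine Angew. Math.* **325** (1981).

[BC21] N. Berestycki and R. Cerf, The random walk penalised by its range in dimensions $d\ge3$. *Ann. H. Lebesgue* **4** (2021).

[BDL26] J. Blanchet, P. Dupuis and H. Liu, Efficient importance sampling of Brownian motion avoiding Poissonian obstacles for long time. arXiv:2610.41234.

[Bol94] E. Bolthausen, Localization of a two-dimensional random walk with an attractive path interaction. *Ann. Probab.* **22** (1994).

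[BDT95] E. Bolthausen, J.-D. Deuschel and Y. Tamura, Laplace approximations for large deviations of nonreversible Markov processes. The nondegenerate case. *Ann. Probab.* **23** (1995).

[BDV15] L. Brasco, G. De Philippis and B. Velichkov, Faber–Krahn inequalities in sharp quantitative form. *Duke Math. J.* **164** (2015).

[BHK07] D. Brydges, R. van der Hofstad and W. König, Joint density for the local times of continuous-time Markov chains. *Ann. Probab.* **35** (2007).

[BM91] D. Brydges and I. Muñoz-Maya, An application of Berezin integration to large deviations. *J. Theoret. Probab.* **4** (1991).

[CGS11] L. H. Y. Chen, L. Goldstein and Q.-M. Shao, *Normal Approximation by Stein's Method*. Springer (2011).

[DFSX20] J. Ding, R. Fukushima, R. Sun and C. Xu, Geometry of the random walk range conditioned on survival among Bernoulli obstacles. *Probab. Theory Related Fields* **177** (2020).

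[DV75] M. D. Donsker and S. R. S. Varadhan, Asymptotics for the Wiener sausage. *Comm. Pure Appl. Math.* **28** (1975).

[FL75] R. Friedberg and J. M. Luttinger, Density of electronic energy levels in disordered systems. *Phys. Rev. B* **12** (1975).

[Fuk11] R. Fukushima, Second order asymptotics for Brownian motion in a heavy tailed Poissonian potential. *Markov Process. Related Fields* **17** (2011).

[GK97] H.-O. Georgii and T. Küneth, Stochastic comparison of point random fields. *J. Appl. Probab.* **34** (1997).

[Joh98] K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices. *Duke Math. J.* **91** (1998).

[KM07] W. Kirsch and B. Metzger, The integrated density of states for random Schrödinger operators. *Proc. Sympos. Pure Math.* **76** (2007).

[LS18] T. Leblé and S. Serfaty, Fluctuations of two dimensional Coulomb gases. *Geom. Funct. Anal.* **28** (2018).

[Lif65] I. M. Lifshitz, Energy spectrum structure and quantum states of disordered condensed systems. *Sov. Phys. Usp.* **7** (1965).

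[Lub84] T. C. Lubensky, Fluctuations in random walks with random traps. *Phys. Rev. A* **30** (1984).

[Lut83] J. M. Luttinger, The asymptotic evaluation of a class of path integrals. II. *J. Math. Phys.* **24** (1983).

[Nak77] S. Nakao, On the spectral distribution of the Schrödinger operator with random potential. *Japan. J. Math.* **3** (1977).

[New80] C. M. Newman, Normal fluctuations and the FKG inequalities. *Comm. Math. Phys.* **74** (1980).

[Pas77] L. A. Pastur, Behavior of some Wiener integrals as $t\to\infty$ and the density of states of Schrödinger equations with random potential. *Theoret. and Math. Phys.* **32** (1977).

[Pov99] T. Povel, Confinement of Brownian motion among Poissonian obstacles in $\mathbb R^d$, $d\ge3$. *Probab. Theory Related Fields* **114** (1999).

[Szn91] A.-S. Sznitman, On the confinement property of two-dimensional Brownian motion among Poissonian obstacles. *Comm. Pure Appl. Math.* **44** (1991).

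[Szn98] A.-S. Sznitman, *Brownian Motion, Obstacles and Random Media*. Springer (1998).
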